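\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{tikz}
\usetikzlibrary{patterns}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\Rnp}{{\mathbb R}^{n+1}}
\newcommand{\Bn}{\overline{\mathbb B}^n}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Balls and Riesz capacity ratios]{Maximality of the ball for Riesz capacity ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
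The ball is shown to maximize the ratio of Riesz capacities $\Capa_q(K)/\Capa_p(K)$ among compact sets in $\Rn$ whenever $p<q$ and $n-2\le q<n$, and the maximizers are classified. This proves the ball conjecture of Clark and Laugesen in dimensions $1$ and $2$. In all dimensions it implies that the ball has least $p$-capacity among sets of given volume, for every $p<n$.

Below the Newtonian exponent, the question is decided in high dimensions: for fixed $p<q$, the ball is a maximizer for all large $n$ if and only if $p\ge-2$. Thus for each pair of exponents, the ball conjecture holds in all but at most finitely many dimensions.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{\bf Introduction}

Replace a compact set $K\subset\Rn$ by the ball having the same Riesz $p$-capacity. Must this ball shrink when the kernel $|x-y|^{-p}$ is made more singular? To say that it shrinks between exponents $p<q$ is to say that balls maximize
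\[
\frac{\Capa_q(K)}{\Capa_p(K)} .
\]
Clark and Laugesen \cite[Conjecture 12]{CL24a} conjectured that they do if
\begin{equation}\label{eq:range}
0\le p<q<n \qquad\text{or}\qquad p<0,\quad p<q,\quad n-2\le q<n ,
\end{equation}
and that balls also maximize the limiting ratio $\Vol_n(K)^{1/n}/\Capa_p(K)$. We call this the \emph{ball conjecture}. The case $(p,q,n)=(0,1,2)$ goes back to P\'olya and Szeg\H{o} \cite{PS45}. It was proved recently by Su, Sun and Xiong \cite{SSX26} and by Deng \cite{D26}, together with the rest of the segment $p=n-2<q<n$.

\subsection*{Overview}
We prove the following results, illustrated in Figure~\ref{fig:pq}:
\begin{itemize}
\item the ball is maximal whenever $p<q$ and $n-2\le q<n$ (Theorem~\ref{th:main}),
\item the ball minimizes $p$-capacity for given volume, for all $p<n$ (Corollary~\ref{co:volume}),
\item for fixed $p<q$ and large $n$, the ball is maximal precisely when $p\ge-2$ (Theorem~\ref{th:highdim}).
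\end{itemize}
The ball conjecture is not proved in full. What remains is the range $0\le p<q<n-2$, in finitely many dimensions for each pair $(p,q)$.

\subsection*{Energy, capacity, and equivalent radius}
Positive, zero and negative exponents can be treated together by means of the increasing kernel
\[
k_p(r)=\frac{1-r^{-p}}{p}\quad(p\ne0),\qquad k_0(r)=\log r,
\]
which satisfies
\begin{equation}\label{eq:product}
k_p(ab)=k_p(a)+a^{-p}k_p(b).
\end{equation}
Put $E_p(\mu)=\iint k_p(|x-y|)\,d\mu(x)d\mu(y)$. The Riesz $p$-capacity of a nonempty compact set $K\subset\Rn$ is defined by
\[
k_p\big(\Capa_p(K)\big)=\max_\mu E_p(\mu),
\]
where $\mu$ ranges over probability measures on $K$. This is the capacity used in \cite{CL24a}. It scales linearly, and it is the logarithmic capacity when $p=0$. A maximizing $\mu$ is a \emph{$p$-equilibrium measure}. For $p<n$, the ball with the same capacity as $K$ has radius
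\[
\rad_p(K)=\frac{\Capa_p(K)}{\Capa_p(\Bn)} .
\]
Balls are always closed and of positive radius. We call a set \emph{$p$-negligible} if all its compact subsets have zero $p$-capacity, when $p\ge0$, or if it is empty, when $p<0$.

Write points of $\Rnp$ as $X=(x,z)$, and identify $\Rn$ with $\{z=0\}$. If $p>-2$ and $\Capa_p(K)>0$, then the equilibrium measure $\mu$ is unique, and we define the potential
\[
g_{K,p}(X)=\int k_p\!\left(\frac{|X-y|}{\Capa_p(K)}\right)d\mu(y),\qquad X\in\Rnp .
\]

\subsection*{Known properties}
We use the following facts. See \cite[Theorem 1, Section 9, Appendix A]{CL24a}, \cite{CL24b}, \cite[Chapter 4]{BHS19}, \cite{L72} and, for negative exponents, \cite{B56}.

\smallskip
(P1) $\Capa_p(K)$ decreases with $p$. For $p<0$ it lies between $2^{1/p}\diam(K)$ and $\diam(K)$, and it equals the former if $n=1$ and $p\le-1$. Also $\rad_q(K)\to(\Vol_n(K)/\Vol_n(\Bn))^{1/n}$ as $q\nearrow n$.

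(P2) $\Capa_p(\Bn)$ is continuous in $p<n$, and equals $2^{1+1/p}$ for $p\le-2$ and $1$ for $p=n-2$. The equilibrium measure of the ball is uniform on the boundary sphere if $-2<p\le n-2$, and has a positive density on the ball if $n-2<p<n$. For $n-2\le p<n$,
\[
\Capa_p(\Bn)^p=c_p:=\frac{\Gamma(n/2)}{\Gamma(1+p/2)\,\Gamma((n-p)/2)} .
\]

(P3) (Frostman) For $-2<p<n$ one has $g_{K,p}\ge0$ on $\supp\mu$, and $g_{K,p}\le0$ on $K$ outside a $p$-negligible set. If also $p\ge n-2$, then $g_{K,p}\ge0$ on $\Rn$ and hence on $\Rnp$. (When $n=1$ and $p<0$, this last fact holds because the potential is continuous, is concave on each interval complementary to $\supp\mu$, and tends to $+\infty$.)

(P4) For $p<n$, a $p$-negligible Borel set has volume zero and is $q$-negligible for $q>p$. Compact sets differing by a $p$-negligible set have the same $p$-capacity. If compact sets $K_j$ decrease to $K$, then $\Capa_p(K_j)\to\Capa_p(K)$. By semicontinuity of the energy, the equilibrium measures then converge weak-$*$ whenever that of $K$ is unique.

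(P5) For $p>-2$,
\[
k_p(r)=\frac{1}{2\Gamma(1+p/2)}\int_0^\infty\big(e^{-t}-e^{-tr^2}\big)\,t^{p/2-1}\,dt .
\]
Gaussians are positive definite, and so $E_p(\mu_1-\mu_2)\le0$ for compactly supported probability measures $\mu_1,\mu_2$ of finite energy.

\subsection*{Related literature}
The closest works are \cite{SSX26} and \cite{D26}. Besides the segment $p=n-2$, Su, Sun and Xiong treat $(p,q)=(0,n-2)$ for $n\ge4$ by rearranging the Newtonian potential, a method suited to exponents $p\le n-4$. Clark and Laugesen \cite[Theorem 13]{CL24a} handled $p\le-2$ with $q=n-2$ or $n-1$ through Szeg\H{o}'s isodiametric inequality. They note in \cite{CL26} that \cite{SSX26} extends the isodiametric inequality to all $q\in[n-2,n)$. Minimality of the ball for given volume is classical when $p=n-2$, and is due to Watanabe \cite{W83} when $n-2<p<n$.

Our proof of Theorem~\ref{th:main} borrows from both recent papers. Its key step, Proposition~\ref{pr:gradient}, is a gradient estimate for $g_{K,p}$. Deng \cite[Section 3]{D26} proved this estimate for $p=n-2$, by H\"older's inequality, and used it to build a comparison function for a larger exponent. Su, Sun and Xiong \cite[Lemmas 3.1 and 3.2]{SSX26} proved it on the hyperplane $z=0$, for $n\ge2$ and $p>n-2$, by inverting and then testing against a superposition of equilibrium measures of balls. We adapt their test measures to obtain the estimate at all heights, after which Deng's construction compares any two exponents above $n-2$. Exponents below $n-2$ are reached by a further argument, a monotonicity formula for weighted Dirichlet integrals.

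Theorem~\ref{th:highdim} comes from showing that a sphere minimizes an attractive--repulsive energy. Davies, Lim and McCann \cite{DLM22} and Frank and Matzke \cite{FM23} proved results of this kind for attraction exponents between $2$ and $4$, where the energy is convex on centered measures. Like them we expand the energy about the sphere, but our attraction exponent $-p$ is less than $2$ and convexity is unavailable.

Symmetry breaking is studied by Burchard, Choksi and Hess-Childs \cite{BCH20} for given diameter, and by Fan \cite{F26} for negative exponents. The simplex and two-point conjectures of \cite{CL24a} are not considered here. As reported in \cite{CL26}, they were proved by Liu \cite{L26}.

\section{\bf Riesz vs.\ Riesz when $q\ge n-2$}

\begin{figure}
\begin{tikzpicture}[scale=0.7]
\fill[blue!25] (-4,4)--(4,4)--(6,6)--(-4,6)--cycle;
\fill[blue!25] (0,0)--(1.4,1.4)--(0,1.4)--cycle;
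\fill[pattern=north west lines,pattern color=blue!40] (0,1.4)--(1.4,1.4)--(4,4)--(0,4)--cycle;
\draw[->] (-4,0)--(7,0) node[right] {$p$};
\draw[->] (0,-0.6)--(0,7) node[above] {$q$};
\draw (-0.6,-0.6)--(6,6);
\draw[ultra thick] (4,4)--(4,6);
\draw (4,0.1)--(4,-0.1) node[below] {$n-2$};
\draw (6,0.1)--(6,-0.1) node[below] {$n$};
\node[left] at (-4,4) {$n-2$};
\node[left] at (-4,6) {$n$};
\node at (-2,5) {Theorem \ref{th:main}};
\draw[->] (2,0.8) node[right] {Theorem \ref{th:highdim}}--(0.5,0.95);
\end{tikzpicture}
\caption{\label{fig:pq} Schematic diagram of the range \eqref{eq:range}. The ball is proved maximal in the solid regions, of which the lower one requires large $n$. The striped region is open. The heavy segment is the case $p=n-2$ of \cite{SSX26,D26}.}
\end{figure}

The main theorem places no lower bound on the smaller exponent.

\begin{theorem}[Ball is maximal when $q\ge n-2$]\label{th:main}
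Let $n\ge1$, $p<q$ and $n-2\le q<n$. If $K\subset\Rn$ is compact with positive $p$-capacity, then
\[
\frac{\Capa_q(K)}{\Capa_p(K)}\le\frac{\Capa_q(\Bn)}{\Capa_p(\Bn)} .
\]
For $(n,q)\ne(1,-1)$, equality holds if and only if there is a ball $B$ such that $K\setminus B$ is $p$-negligible and
\[
\begin{cases}
B\subset K, & q>n-2,\\
\partial B\subset K, & q=n-2 .
\end{cases}
\]
\end{theorem}

When $(n,q)=(1,-1)$ the ratio does not depend on $K$, by (P1). For $n=1$ and $n=2$ the theorem covers all of \eqref{eq:range}. The volume assertion of the ball conjecture follows in every dimension.

\begin{corollary}[Minimizing capacity for given volume]\label{co:volume}
Let $n\ge1$ and $p<n$. If $K\subset\Rn$ is compact with positive volume, then
\[
\Capa_p(K)\ge\Capa_p(\Bn)\left(\frac{\Vol_n(K)}{\Vol_n(\Bn)}\right)^{\!1/n},
\]
with equality if and only if $K$ is the union of a ball and a $p$-negligible set.
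\end{corollary}

This includes the range $0<p<n-2$, which \cite[Section 3]{CL24a} records as having long been open.

The theorem and corollary are deduced in Section~\ref{sec:additional} from two propositions, one for each side of the Newtonian exponent.

\begin{proposition}[Both exponents above $n-2$]\label{pr:above}
Let $n\ge1$ and $n-2<p<q<n$. If $\Capa_q(K)>0$ then $\rad_q(K)\le\rad_p(K)$. The inequality is strict unless the $p$-equilibrium measure of $K$ is that of a ball.
\end{proposition}

\begin{proposition}[Newtonian equilibrium measure as a trial measure]\label{pr:below}
Let $n\ge2$ and $-2<p<n-2$. Suppose $\Capa_{n-2}(K)=1$, let $\mu$ be the $(n-2)$-equilibrium measure of $K$, and let $\sigma$ be the uniform probability measure on the unit sphere. Then $E_p(\mu)\ge E_p(\sigma)$, with equality only if $\mu$ is a translate of $\sigma$.
\end{proposition}

These are proved in Sections~\ref{sec:above} and~\ref{sec:below}.

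\section{\bf High dimensions: results and an open problem}

If the exponents stay fixed while the dimension grows, then eventually $q<n-2$ and Theorem~\ref{th:main} no longer applies. In this regime, symmetry breaks exactly at $p=-2$.

\begin{theorem}[Ball is maximal in high dimensions if and only if $p\ge-2$]\label{th:highdim}\

(a) Given $-2<p_0<q_0$, there exists $n_0$ such that the ball maximizes $\Capa_q(K)/\Capa_p(K)$ whenever $n\ge n_0$ and $p_0\le p<q\le q_0$. The maximizers are the compact sets $K$ for which $\partial B\subset K$ and $K\setminus B$ is $p$-negligible, for some ball $B$.

(b) If $p=-2<q<n$, then the ball is a maximizer.

(c) If $p<-2$ and $p<q$, then for all large $n$ the ball is not a maximizer.
\end{theorem}

The substantial part is (a), whose proof does not supply an explicit $n_0$. It rests on the next result, proved in Section~\ref{sec:sphere}. Up to an additive constant, the kernel $k_p-k_q$ there is the usual difference of power laws.

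\begin{proposition}[Spheres minimize attractive--repulsive energy]\label{pr:sphere}
Given $-2<p_0<q_0$, there exists $n_0$ with the following property. If $n\ge n_0$ and $p_0\le p<q\le q_0$, then among compactly supported probability measures on $\Rn$, the energy
\[
\iint(k_p-k_q)(|x-y|)\,d\mu(x)d\mu(y)
\]
is minimized by the uniform measure on a sphere of a certain radius, uniquely up to translation.
\end{proposition}

The two theorems suggest extending the unresolved part of the ball conjecture down to $p=-2$.

\begin{conjecture}
For every compact $K\subset\Rn$, the function $p\mapsto\rad_p(K)$ is nonincreasing on $[-2,n)$.
\end{conjecture}

By Theorem~\ref{th:main}, only the interval $[-2,n-2)$ is in question. Our method for that theorem needs one of the two potentials to be nonnegative on all of $\Rn$. Below $n-2$ this fails even for the ball.

\section{\bf A gradient estimate for equilibrium potentials}\label{sec:gradient}

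Throughout this section $n-2\le p<n$ and $p>-1$. The compact set $K$ has positive $p$-capacity and equilibrium measure $\mu$. We abbreviate $k=k_p$ and $g=g_K=g_{K,p}$, and put $\alpha=(n-p)/2$. Let
\[
L_p=\Delta+\frac{p+1-n}{z}\,\partial_z
\]
be the Caffarelli--Silvestre operator \cite{CS07}, where $\Delta$ and $\nabla$ act on all $n+1$ variables. All our functions are even in $z$, and on $\{z=0\}$ we read $z^{-1}\partial_z$ as $\partial_z^2$. Differentiating the kernel shows that $L_pg=0$ outside $K$.

Define
\[
\Omega=\Rnp\setminus K\quad\text{if }p>n-2,\qquad\Omega=\{z\ne0\}\quad\text{if }p=n-2 .
\]
Then $g>0$ on $\Omega$. Indeed, $g(x,z)>g(x,0)\ge0$ for $z\ne0$. If $p>n-2$ then $\Delta_xg<0$ on $\Rn\setminus K$, so that $g$ cannot attain its minimum value $0$ there.

\subsection*{The ball}
Define
\[
G(t)=G_p(t)=\frac{c_p}{2}\int_t^1\theta^{p/2-1}(1-\theta)^{\alpha-1}\,d\theta\quad(0<t\le1),\qquad G(t)=0\quad(1\le t\le\infty).
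\]
The next lemma is the classical calculation in oblate spheroidal coordinates.

\begin{lemma}[Potential of a ball]\label{le:ball}
Let $B\subset\Rn$ be the ball with center $c$ and radius $r$. For $X\notin B$ one has $g_B(X)=G(t)$, where $t=t(X)\in(0,1)$ is determined by
\begin{equation}\label{eq:spheroid}
t|x-c|^2+\frac{t}{1-t}\,z^2=r^2 .
\end{equation}
Further, $|\nabla t|^2=-2t(1-t)\,t_z/z$.
\end{lemma}

\begin{proof}
Take $B=\Bn$ and put $\lambda=(1-t)/t$, so that $|x|^2/(1+\lambda)+z^2/\lambda=1$. The function $\lambda$ is smooth outside $B$, tends to $0$ at $B$, and equals $|X|^2+O(1)$. Implicit differentiation gives
\[
\frac{\lambda_z}{z}=\frac{|\nabla\lambda|^2}{2\lambda},\qquad
\Delta\lambda=\frac{|\nabla\lambda|^2}{2}\left(\frac{n}{1+\lambda}+\frac1\lambda\right).
\]
The first identity is equivalent to the stated formula for $|\nabla t|^2$. Since $dG(t)/d\lambda$ is a constant multiple of $(1+\lambda)^{-n/2}\lambda^{-(p+2-n)/2}$, the two identities imply $L_p(G(t))=0$.

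Both $G(t)$ and $g_B$ are continuous and vanish on $B$ (Lemma~\ref{le:regular} in the Appendix). At infinity each has the form $\text{const.}+c_pk(|X|)+O(|X|^{-p-1})$. They therefore coincide, by Lemma~\ref{le:maxprinciple} applied to $\pm(G(t)-g_B)$.
\end{proof}

In particular $G$ decreases from $G(0+)=k(\infty)$ to $G(1)=0$. For a general set $K$ we may thus define
\[
T=T_{K,p}:\Rnp\to(0,1]\qquad\text{by}\qquad G(T)=g .
\]
On $\Omega$ this function is smooth and less than $1$. It satisfies an inequality in which neither $p$ nor $n$ appears.

\begin{proposition}[Gradient estimate]\label{pr:gradient}
On $\Omega$,
\begin{equation}\label{eq:gradient}
|\nabla T|^2\le-2T(1-T)\,\frac{T_z}{z} .
\end{equation}
The inequality is strict at every point of $\Omega$, unless $\mu$ is the equilibrium measure of a ball.
\end{proposition}

\subsection*{Sweeping onto Apollonian balls}
Given $X\in\Rnp$ and $b\in\Rn$ with $b\ne X$, put
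\[
h(y)=\frac{|y-b|^2}{|X-y|^2},\qquad B_t=\{y\in\Rn:h(y)\le t\},\qquad0<t<1 .
\]
Completing the square shows that $B_t$ is the ball with center $c=(b-tx)/(1-t)$ whose radius satisfies \eqref{eq:spheroid}. Hence
\begin{equation}\label{eq:apollonius}
g_{B_t}(X)=G(t).
\end{equation}
Conversely, each ball not containing $X$ is of this form, with $t$ given by \eqref{eq:spheroid} and $b=tx+(1-t)c$.

\begin{lemma}\label{le:sweep}
Suppose $\Capa_p(K)=1$ and $X\in\Omega$. For $b$ and $t$ as above,
\begin{equation}\label{eq:sweep}
g(X)+\int|X-y|^{-p}\,G\!\left(\frac{t}{h(y)}\right)d\mu(y)\ge G(t).
\end{equation}
If equality holds, then $g=0$ almost everywhere on $B_t$.
\end{lemma}

\begin{proof}
Fix a ball $B$, and for now let $X$ vary. We use M.~Riesz's construction of balayage by inversion.

For $y\in\Rn\setminus B$, let $*$ denote inversion in the unit sphere of $\Rnp$ centered at $y$. The ball $B^*$ is a dilate of $B$ about $y$, and so $g_{B^*}(y)=g_B(y)$. Write $\mu^*$ and $C^*$ for its equilibrium measure and capacity. Since $|X-y|\,|X^*-w^*|=|w^*-y|\,|X-w|$, two applications of \eqref{eq:product} give, for $X\ne y$,
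\begin{align}
k(|X-y|)+|X-y|^{-p}g_{B^*}(X^*)
&=\int k\!\left(\frac{|w^*-y|}{C^*}\,|X-w|\right)d\mu^*(w^*)\notag\\
&=g_B(y)+\int k(|X-w|)\,d\nu_y(w).\label{eq:kelvin}
\end{align}
Here $\nu_y$ is the positive measure on $B$ obtained by inverting $(|w^*-y|/C^*)^{-p}\,d\mu^*(w^*)$. For $y\in B$ let $\nu_y$ be the unit mass at $y$. Denote the right side of \eqref{eq:kelvin} by $H(X,y)$, for all $X\in\Rnp$ and $y\in\Rn$.

If $X$ or $y$ lies in $B$, then $H(X,y)=k(|X-y|)$. Otherwise, represent $B$ as $\{h\le t\}$ with respect to $X$. Because
\[
\frac{|w^*-b^*|^2}{|X^*-w^*|^2}=\frac{h(w)}{h(y)},
\]
$B^*$ is the Apollonian ball for $X^*$ and $b^*$ with parameter $t/h(y)<1$. By \eqref{eq:apollonius},
\begin{equation}\label{eq:H}
H(X,y)=k(|X-y|)+|X-y|^{-p}\,G\big(t/h(y)\big),\qquad X\notin B,\quad X\ne y .
\end{equation}
This formula holds also for $y\in B$, where its last term vanishes.

If $X=x\in\Rn$ and $B$ has center $0$ and radius $r$, then $t=r^2/|x|^2$ and $b=tx$, so that
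\[
\frac{t}{h(y)}=\frac{r^2|x-y|^2}{|x|^2|y|^2-2r^2x\cdot y+r^4}.
\]
Thus $H(x,y)=H(y,x)$ on $\Rn\times\Rn$. The function
\[
\Lambda(X)=\int H(X,y)\,d\mu(y)-g_B(X)
\]
consequently satisfies
\[
\Lambda(x)=\int g\,d\nu_x\ge0\quad\text{on }\Rn,\qquad\Lambda=g\quad\text{on }B .
\]
For $z\ne0$, apply the Poisson formula of Lemma~\ref{le:poisson} to $H(\cdot,y)$ and to $g_B$, each of which is a potential plus a constant. It yields $\Lambda(X)=\int\Lambda\,dP_X\ge0$. (The order of integration may be changed since $H(x,y)\ge k(|x-y|)$ for $x\ne y$.) In view of \eqref{eq:apollonius} and \eqref{eq:H}, the inequality $\Lambda(X)\ge0$ for $B=B_t$ is \eqref{eq:sweep}.

Suppose $\Lambda(X)=0$. If $z\ne0$, then $g=0$ almost everywhere on $B$ because $P_X$ has a positive density. If $z=0$, then $p>n-2$ and the same follows because $\nu_x$ has a positive density on $B$.
\end{proof}

\subsection*{Proof of Proposition~\ref{pr:gradient}}
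Rescale so that $\Capa_p(K)=1$, fix $X\in\Omega$, and write $T=T(X)$. Choose
\[
S=\int|X-y|^{-p-2}\,d\mu(y),\qquad b=\frac1S\int y\,|X-y|^{-p-2}\,d\mu(y).
\]
Then $g_z/z=S>0$ and $\nabla g=S(X-b)$ at $X$. After multiplication by $G'(T)^2$, inequality \eqref{eq:gradient} reads
\begin{equation}\label{eq:gradient2}
|\nabla g|^2\le c_p\,T^{p/2}(1-T)^\alpha\,\frac{g_z}{z} .
\end{equation}
It holds strictly if $b=X$, so assume $b\ne X$. Expanding $|X-y|^2$ about the mean $b$ gives
\begin{equation}\label{eq:variance}
1-pG(T)=\int|X-y|^{-p}\,d\mu(y)=J+\frac{|\nabla g|^2}{S},\qquad
J:=\int|X-y|^{-p}h(y)\,d\mu(y).
\end{equation}

The beta integral shows that $\int_0^1G\,dt=1/n$. Therefore $\int_0^TG(t/h)\,dt\le h/n$, with equality only if $h\le T$. Integrating \eqref{eq:sweep} over $0<t<T$, we obtain
\begin{align*}
J\ge n\int_0^T\big(G(t)-G(T)\big)\,dt
&=\frac{nc_p}{2}\int_0^T\theta^{p/2}(1-\theta)^{\alpha-1}\,d\theta\\
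&=1-pG(T)-c_p\,T^{p/2}(1-T)^\alpha .
\end{align*}
In the last equality, both sides have the same derivative in $T$ and equal $1$ at $T=1$. Substitution in \eqref{eq:variance} proves \eqref{eq:gradient2}.

If equality holds, then $\mu$ is supported in the ball $B=B_T$, and $g=0$ almost everywhere on $B$. By Lemma~\ref{le:regular}, both $g$ and $g_B$ vanish identically on $B$. Let $\mu_B$ be the equilibrium measure of $B$. Evaluating $\iint k(|x-y|)\,d\mu\,d\mu_B$ in the two possible orders gives $k(1)=k(\Capa_p(B))$. Hence $\mu$ has the maximal energy on $B$, and so $\mu=\mu_B$. \qed

\section{\bf Proof of Proposition~\ref{pr:above}: two exponents above $n-2$}\label{sec:above}

Let $T=T_{K,p}$ and $a=\rad_q(K)/\rad_p(K)$. We apply the maximum principle to
\[
D=G_q(T)-a^{-q}g_{K,q}.
\]

\subsection*{Step 1. $D$ is a subsolution}
Outside $K$ we have $L_p(G_p(T))=0$ and $L_qg_{K,q}=0$. Also $L_q-L_p=(q-p)z^{-1}\partial_z$ and
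\[
\frac{G_q''(t)}{G_q'(t)}-\frac{G_p''(t)}{G_p'(t)}=\frac{q-p}{2t(1-t)} .
\]
The chain rule therefore gives
\begin{equation}\label{eq:subsolution}
L_qD=(q-p)\,G_q'(T)\left(\frac{T_z}{z}+\frac{|\nabla T|^2}{2T(1-T)}\right)\ge0\qquad\text{on }\Rnp\setminus K,
\end{equation}
by Proposition~\ref{pr:gradient} and because $G_q'<0$.

\subsection*{Step 2. Behavior at infinity}
By Lemma~\ref{le:ball}, $G_p(t)$ is the potential of $\Bn$ at a point of $\Rn$ at distance $t^{-1/2}$ from the origin. Since the kernel is increasing,
\[
G_p(t)=k_p\!\left(\frac{t^{-1/2}+O(1)}{\Capa_p(\Bn)}\right),\qquad
g_{K,p}(X)=k_p\!\left(\frac{|X|+O(1)}{\Capa_p(K)}\right),
\]
and likewise for $q$. Thus $T^{-1/2}=|X|/\rad_p(K)+O(1)$, and \eqref{eq:product} yields
\begin{equation}\label{eq:infinity}
D(X)=k_q(a)+O(|X|^{-q-1}).
\end{equation}

\subsection*{Step 3. The inequality}
Suppose first that $K$ is a union of balls. Then $D$ is continuous on $\Rnp$ and vanishes on $K$, by Lemma~\ref{le:regular}. Hence $D\le0$ by Lemma~\ref{le:maxprinciple}.

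For general $K$, apply this conclusion to $K+j^{-1}\Bn$ and let $j\to\infty$. The capacities converge by (P4), as do the potentials at each point outside $K$. So again $D\le0$ outside $K$. Since $q>-1$, we deduce from \eqref{eq:infinity} that $k_q(a)\le0$, which means $a\le1$.

\subsection*{Step 4. Strictness}
If the $p$-equilibrium measure of $K$ is not that of a ball, then \eqref{eq:subsolution} is strict. Then $D$ has no local maximum outside $K$, and so $D<0$ there. Take a ball in $\Rnp$ centered at the origin and containing $K$ in its interior. On its boundary, $D+\e\le0$ for some $\e>0$. Lemma~\ref{le:maxprinciple} extends this bound to the exterior, whence $k_q(a)\le-\e$ and $a<1$. \qed

\section{\bf Proof of Proposition~\ref{pr:below}: passing below $n-2$}\label{sec:below}

Translate so that $\mu$ has its center of mass at the origin. Put $g=g_{K,n-2}$ and $\rho=T_{K,n-2}^{-1/2}$. Then $g=k_{n-2}(\rho)$ and $\nabla g=\rho^{1-n}\nabla\rho$. We work in the halfspace $\{z>0\}$, where $\rho>1$, $g_z>0$, and
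\begin{equation}\label{eq:deng}
\Delta g=\frac{g_z}{z}\ge\frac{\rho^n}{\rho^2-1}\,|\nabla g|^2
\end{equation}
by \eqref{eq:gradient2}. The centering ensures that as $|X|\to\infty$,
\begin{equation}\label{eq:rho}
\rho=|X|+O(|X|^{-1}),\qquad\nabla g=|X|^{-n}X+O(|X|^{-n-1}).
\end{equation}
Let $\delta=n-2-p>0$, and let $\omega$ be the integral of $z^{\delta-1}$ over the upper unit hemisphere in $\Rnp$. We will evaluate
\[
I_K(A)=\int_{\{\rho<A,\ z>0\}}z^{\delta-1}|\nabla g|^2\,dX
\]
in two ways.

\subsection*{Step 1. The finite part of $I_K$ is the $p$-energy}
We claim that
\begin{equation}\label{eq:finitepart}
I_K(A)=\omega\,k_p(A)+C_0-C_1E_p(\mu)+o(1)\qquad\text{as }A\to\infty,
\end{equation}
with constants $C_0\in\R$ and $C_1>0$ that depend only on $n$ and $p$.

For $y,y'$ in a fixed bounded subset of $\Rn$, at distance $\ell=|y-y'|>0$, define
\[
J_A(y,y')=\int_{\{|X|<A,\ z>0\}}z^{\delta-1}\,\frac{(X-y)\cdot(X-y')}{|X-y|^n\,|X-y'|^n}\,dX .
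\]
The singularities at $y$ and $y'$ are integrable. Suppose first that $y'=-y$. The integrand is then $z^{\delta-1}|X|^{2-2n}(1+O(\ell^2|X|^{-2}))$ for $|X|\ge\ell$. By scaling, $J_A=\ell^{-p}j(A/\ell)$ for a function $j$ with $j'(A)=\omega A^{-p-1}+O(A^{-p-3})$. Since $p>-2$, it follows that $j(A)=\omega k_p(A)+C_0+O(A^{-p-2})$. Hence
\begin{equation}\label{eq:JA}
J_A(y,y')=\omega\,k_p(A)+C_0-C_1k_p(\ell)+O(A^{-p-2}),\qquad C_1=\omega+pC_0 .
\end{equation}
For general $y,y'$, move the origin to their midpoint $v$. The hemisphere becomes the radial graph $A-v\cdot\theta+O(A^{-1})$ over unit vectors $\theta$. The first order term integrates to zero, being odd in the horizontal part of $\theta$, and the remaining change in the integral is $O(A^{-p-2})$. So \eqref{eq:JA} holds in general, uniformly in $y,y'$.

The same scaling bounds the integral of the absolute value of the integrand by $C(A)(1+|k_p(\ell)|)$. The measure $\mu$ has finite $(n-2)$-energy, hence has finite $p$-energy and no atoms. We may thus integrate \eqref{eq:JA} against $\mu\times\mu$ and use Fubini's theorem. This gives \eqref{eq:finitepart} with $\{|X|<A\}$ in place of $\{\rho<A\}$. By \eqref{eq:rho}, changing from one region to the other costs only $O(A^{-p-2})$.

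To find the sign of $C_1$, let $\nu$ be the difference of the uniform probability measures on two distinct spheres. Integrating \eqref{eq:JA} against $\nu\times\nu$ and letting $A\to\infty$ expresses $-C_1E_p(\nu)$ as the weighted Dirichlet integral of a nonconstant function. Since $E_p(\nu)\le0$ by (P5), we conclude $C_1>0$.

\subsection*{Step 2. A monotone flux}
The vector field
\[
Y=z^{\delta-1}(\rho^2-1)^{-\delta/2}\,\nabla g
\]
satisfies, by \eqref{eq:deng},
\[
\dv Y=\delta\,z^{\delta-1}(\rho^2-1)^{-\delta/2}\left(\frac{g_z}{z}-\frac{\rho^n}{\rho^2-1}|\nabla g|^2\right)\ge0 .
\]
Let $F(r)=\int_{\{\rho=r,\ z>0\}}|Y|\,dS$ be its flux through a level set. The coarea formula gives
\begin{equation}\label{eq:coarea}
I_K(A)=\int_1^AF(r)\,(r^2-1)^{\delta/2}\,r^{1-n}\,dr ,
\end{equation}
and in particular $F$ is locally integrable on $(1,\infty)$.

Take $0\le\chi\in C_c^\infty(1,\infty)$. Since $g_z>0$, the divergence theorem shows that
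\[
\int_{\{z>\e\}}\big(\chi'(\rho)\,\nabla\rho\cdot Y+\chi(\rho)\dv Y\big)\,dX=-\int_{\{z=\e\}}\chi(\rho)\,Y_{n+1}\,dx\le0 .
\]
Thanks to this sign, no regularity of $K$ is needed. Letting $\e\to0$,
\begin{equation}\label{eq:flux}
-\int_1^\infty\chi'F\,dr\ge\int_{\{z>0\}}\chi(\rho)\dv Y\,dX\ge0 .
\end{equation}
So $F$ agrees almost everywhere with a nondecreasing function. Its limit at infinity is $\omega$, because \eqref{eq:rho} implies
\[
\int_A^{2A}F\,dr=\int_{\{A<\rho<2A,\ z>0\}}\nabla\rho\cdot Y\,dX=(\omega+o(1))A .
\]
Therefore $F\le\omega$ almost everywhere.

\subsection*{Step 3. Comparison with the ball}
For $K=\Bn$ we have $\dv Y=0$ by Lemma~\ref{le:ball}. The boundary term above is then $O(\e^\delta)$, since $g_z=O(z)$ away from the ball. Hence $F\equiv\omega$ in this case. Subtracting \eqref{eq:finitepart} and \eqref{eq:coarea} for $K$ from the same formulas for $\Bn$, we arrive at
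\[
C_1\big(E_p(\mu)-E_p(\sigma)\big)=\int_1^\infty\big(\omega-F(r)\big)(r^2-1)^{\delta/2}\,r^{1-n}\,dr\ge0 .
\]
If $\mu\ne\sigma$, then $\dv Y>0$ by Proposition~\ref{pr:gradient}. So $F$ is nonconstant by \eqref{eq:flux}, and the last integral is positive. \qed

\section{\bf Proof of Proposition~\ref{pr:sphere}: spheres in high dimensions}\label{sec:sphere}

In this section, the positive constants $c,C$ depend only on $p_0$ and $q_0$, and limits as $n\to\infty$ are uniform in $p_0\le p<q\le q_0$. Define
\[
\Phi(\tau)=\frac{k_p(\sqrt\tau)-k_q(\sqrt\tau)}{q-p},\qquad W(\mu)=\iint\Phi(|x-y|^2)\,d\mu\,d\mu .
\]
Then $\Phi(1)=0$ and
\[
\Phi'(\tau)=\frac{\log\tau}{4(q-p)}\int_p^q\tau^{-u/2-1}\,du .
\]
Thus $\Phi$ decreases on $(0,1)$ and increases on $(1,\infty)$, with $\Phi''(1)=1/4$ and
\begin{equation}\label{eq:well}
\Phi(\tau)\ge c\min\{1,(\tau-1)^2\}.
\end{equation}
Also, $\Phi$ and its first three derivatives are bounded in absolute value by $C(\tau^C+\tau^{-C})$.

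We will show that moving mass off the optimal sphere raises $W$ to first order in the measure, while the second order term can recover only a small fraction of that increase.

\subsection*{Step 1. The potential of the sphere}
Let $\Theta$ be one coordinate of a uniformly random unit vector in $\Rn$. Its density is proportional to $(1-\theta^2)^{(n-3)/2}$. So $\Theta\to0$ in probability, and $\mathbb E(1-\Theta^2)^{-M}$ stays bounded as $n\to\infty$, for each fixed $M$. These moment bounds justify the limits of expectations below.

Define $R$ by
\[
R^{q-p}=\frac{\mathbb E(2-2\Theta)^{-q/2}}{\mathbb E(2-2\Theta)^{-p/2}},
\]
and now let $\sigma$ be the uniform probability measure on $\{|x|=R\}$. This choice makes $W$ stationary under dilation of $\sigma$. Since $\partial_u\log\mathbb E(2-2\Theta)^{-u/2}\to-\frac12\log2$ uniformly on $[p_0,q_0]$, we have $R^2\to1/2$.

Write $s=s(x)=|x|^2-R^2$. The potential of $\sigma$ is
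\[
\varphi(s)=\int\Phi(|x-y|^2)\,d\sigma(y)=\mathbb E\,\Phi\big(2R^2+s-2R|x|\Theta\big),
\]
and it satisfies $\varphi(0)=W(\sigma)$ and, by stationarity, $\varphi'(0)=0$. The argument of $\Phi$ here is at least $R^2(1-\Theta^2)$. Hence $\varphi(s)-\Phi(1+s)\to0$ uniformly for $-R^2\le s\le3$, and with two derivatives for $|s|\le1/4$. In particular $W(\sigma)\to0$, and $\varphi''\ge1/8$ on a fixed neighborhood of $0$ when $n$ is large. For $s>3$, the event $\Theta\le0$ shows that $\varphi(s)\ge\Phi(s)/2$. Together with \eqref{eq:well}, these facts give for large $n$ that
\begin{equation}\label{eq:linear}
\varphi(s)-W(\sigma)\ge c\,w(s),\qquad
w(s):=\begin{cases}s^2,&s\le3,\\ \Phi(s),&s>3.\end{cases}
\end{equation}

\subsection*{Step 2. Gaussian decomposition}
By (P5),
\begin{equation}\label{eq:gaussian}
\Phi(\tau)=\int_0^\infty(e^{-t\tau}-e^{-t})\,m(t)\,dt,\qquad
m(t)=\frac{1}{2(q-p)}\left(\frac{t^{q/2-1}}{\Gamma(1+\frac q2)}-\frac{t^{p/2-1}}{\Gamma(1+\frac p2)}\right).
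\end{equation}
The weight $m$ changes sign once, from negative to positive, at a point $t_0\in[c,C]$. It obeys $|m(t)|\le C(1+|\log t|)(t^{p_0/2-1}+t^{q_0/2-1})$, so that $t|m(t)|$ is integrable near $0$.

Since $\int_0^\infty t^2e^{-t}m\,dt=\Phi''(1)=1/4$, we can fix $t_1>t_0$ and $\e\in(0,1)$, depending only on $p_0$ and $q_0$, such that for large $n$
\begin{equation}\label{eq:modes}
\int_0^{t_1}t^je^{-2R^2t}\,(m-\e|m|)\,dt>0,\qquad j=2,3,\dots
\end{equation}
It suffices to arrange this for $j=2$, because $(t^{j-2}-t_0^{j-2})(m-\e|m|)\ge0$.

We also need the bound
\begin{equation}\label{eq:tail}
\int_0^{t_1}|m|\min\{1,ts\}\,dt\le C\,\Phi(s),\qquad s\ge3 .
\end{equation}
For $t\le t_0$ we have $\min\{1,ts\}\le C(e^{-t}-e^{-ts})$, and so the left side is at most $C(\Phi(s)+1)$ by \eqref{eq:gaussian}. Now \eqref{eq:tail} follows from \eqref{eq:well}.

\subsection*{Step 3. Concentration of competitors}
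If the proposition is false, then along a sequence $n\to\infty$ there are exponents $p,q$ and measures $\mu$, none a translate of $\sigma$, with $W(\mu)\le W(\sigma)$. Translate $\mu$ so that the function $f(v)=\int e^{-t_1|x-v|^2}\,d\mu(x)$ is maximal at $v=0$. Then
\begin{equation}\label{eq:center}
\int x\,e^{-t_1|x|^2}\,d\mu(x)=0 .
\end{equation}
We claim that for independent points $x,y$ with law $\mu$,
\begin{equation}\label{eq:concentration}
s(x)\to0\quad\text{and}\quad x\cdot y\to0\qquad\text{in probability}.
\end{equation}

By \eqref{eq:well} and $W(\mu)\to0$, we know $|x-y|\to1$ in probability. If $\bar x$ is the average of $N$ further independent points $x_i$, then
\[
|x-\bar x|^2=\frac1N\sum_i|x-x_i|^2-\frac{1}{2N^2}\sum_{i,j}|x_i-x_j|^2\to\frac12+\frac1{2N}
\]
in probability. Letting $N$ grow slowly and fixing suitable values of $\bar x$, we obtain points $v=v_n$ with $|x-v|^2\to1/2$ in probability. It follows that $(x-v)\cdot(y-v)\to0$ in probability.

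Let $\mu'$ be the restriction of $\mu$ to $\{|x-v|\le1\}$. The operator norm of its second moment matrix is at most the Hilbert--Schmidt norm, so for any unit vectors $\xi=\xi_n$,
\[
\left(\int\big((x-v)\cdot\xi\big)^2d\mu'\right)^{\!2}\le\iint\big((x-v)\cdot(y-v)\big)^2\,d\mu'd\mu'\to0 .
\]
Taking $\xi$ parallel to $v$ shows that $|x|^2=1/2+|v|^2+o(1+|v|)$ in probability. Since $f(0)\ge f(v)\to e^{-t_1/2}$, we must have $|v|\to0$. This proves \eqref{eq:concentration}.

\subsection*{Step 4. The quadratic term}
Let $\nu=\mu-\sigma$ and $Q(t)=\iint e^{-t|x-y|^2}\,d\nu\,d\nu$. Then $Q(t)>0$ for $t>0$, because $\nu\ne0$. Since $\nu$ has total mass zero and $m>0$ beyond $t_1$, formulas \eqref{eq:linear} and \eqref{eq:gaussian} give
\begin{equation}\label{eq:expand}
W(\mu)-W(\sigma)=2\int\big(\varphi(s)-W(\sigma)\big)\,d\mu+W(\nu)
>2c\int w(s)\,d\mu+\int_0^{t_1}mQ\,dt .
\end{equation}
(Fubini's theorem applies for $t<t_1$ by compact support, and for $t>t_1$ by positivity and finiteness of the energies.)

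Expand $e^{2tx\cdot y}$ in its power series to find
\[
Q(t)=e^{-2R^2t}\sum_{j=0}^\infty\frac{(2t)^j}{j!}\,|M_j(t)|^2,\qquad M_j(t)=\int e^{-ts}\,x^{\otimes j}\,d\nu(x).
\]
Here $M_1(t_1)=0$ by \eqref{eq:center}. Because $s=0$ on the support of $\sigma$,
\[
M_0(t)=\int(e^{-ts}-1)\,d\mu,\qquad M_j(t)-M_j(t_1)=\int(e^{-ts}-e^{-t_1s})\,x^{\otimes j}\,d\mu .
\]
For $j\ge1$ we use the elementary inequality
\[
m\,|M_j(t)|^2\ge(m-\e|m|)\,|M_j(t_1)|^2-\frac2\e\,|m|\,|M_j(t)-M_j(t_1)|^2 .
\]
The terms with $|M_j(t_1)|^2$ contribute nonnegatively to $\int_0^{t_1}mQ\,dt$, by \eqref{eq:modes} and $M_1(t_1)=0$. Summing the others gives
\begin{equation}\label{eq:errors}
\int_0^{t_1}mQ\,dt\ge\iint\Big(H_0-\frac2\e H_1\Big)\,d\mu\,d\mu,
\end{equation}
where, with $s=s(x)$ and $s'=s(y)$,
\begin{align*}
H_0(x,y)&=\int_0^{t_1}m\,e^{-2R^2t}(e^{-ts}-1)(e^{-ts'}-1)\,dt,\\
H_1(x,y)&=\int_0^{t_1}|m|\,e^{-2R^2t}(e^{-ts}-e^{-t_1s})(e^{-ts'}-e^{-t_1s'})(e^{2tx\cdot y}-1)\,dt .
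\end{align*}

Both kernels are bounded in absolute value by $C\sqrt{w(s)w(s')}$. To see this, note that $(e^{2tx\cdot y}-1)^2\le(e^{2t|x|^2}-1)(e^{2t|y|^2}-1)$. By Cauchy--Schwarz it is then enough to check that
\[
\int_0^{t_1}|m|\Big((1-e^{-ts})^2+(1-e^{-(t_1-t)s})^2(1-e^{-2t|x|^2})\Big)dt\le C\,w(s).
\]
The expression in large parentheses is at most $Cts^2$ when $-R^2\le s\le3$. It is at most $C\min\{1,ts\}$ when $s>3$, and there \eqref{eq:tail} applies.

\subsection*{Step 5. Conclusion}
Put $\psi(x)=\operatorname{sgn}(s)\sqrt{w(s)}$, which equals $s$ for $s\le3$. Let $\kappa=\int_0^{t_1}t^2e^{-2R^2t}m\,dt$, so that $0<\kappa\le C$. By Step 4 we may write
\[
H_0-\frac2\e H_1=\psi(x)\psi(y)\big(\kappa+Z(x,y)\big),\qquad|Z|\le C,
\]
taking $Z=0$ where $\psi(x)\psi(y)=0$. The formulas for $H_0$ and $H_1$ show that $|Z|\le C(|s|+|s'|+|x\cdot y|)$ when $s,s'\le3$. Hence $\|Z\|_{L^2(\mu\times\mu)}\to0$ by \eqref{eq:concentration}.

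The term containing $\kappa$ integrates to $\kappa(\int\psi\,d\mu)^2\ge0$. From \eqref{eq:expand}, \eqref{eq:errors} and Cauchy--Schwarz, we obtain
\[
W(\mu)-W(\sigma)>\big(2c-\|Z\|_{L^2(\mu\times\mu)}\big)\int w(s)\,d\mu\ge0
\]
for large $n$. This contradicts the choice of $\mu$. \qed

\section{\bf Additional proofs}\label{sec:additional}

\subsection*{Proof of Theorem~\ref{th:main}}
We must show $\rad_q(K)\le\rad_p(K)$, and may assume the left side is positive.

If $p>n-2$, this is Proposition~\ref{pr:above}. If $p=n-2<q$, then for $p<u<q$ we have $\rad_q(K)\le\rad_u(K)\le\Capa_p(K)/\Capa_u(\Bn)$ by (P1), and we let $u\searrow p$.

Next suppose $p<q=n-2$. For $n=1$, both radii equal $\diam(K)/2$. For $n\ge2$ and $p>-2$, normalize so that $\rad_{n-2}(K)=1$. Proposition~\ref{pr:below} and (P2) give
\[
k_p(\Capa_p(K))\ge E_p(\mu)\ge E_p(\sigma)=k_p(\Capa_p(\Bn)).
\]
For $n\ge2$ and $p\le-2$, (P1), (P2) and the isodiametric inequality \cite[Theorem 13]{CL24a} give
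\begin{equation}\label{eq:diam}
\rad_p(K)\ge\tfrac12\diam(K)\ge\rad_{n-2}(K).
\end{equation}
Finally, the case $p<n-2<q$ follows by passing through the exponent $n-2$.

\subsection*{Equality statement in Theorem~\ref{th:main}}
Sets of the stated form give equality, by (P2) and (P4). Conversely, suppose $\rad_p(K)=\rad_q(K)=1$. We first find a unit ball $B$ with $B\subset K$ if $q>n-2$, or with $\partial B\subset K$ if $q=n-2$.

If $q>n-2$, choose $u$ with $\max\{p,n-2\}<u<q$. Then $\rad_u(K)=1$ by the inequality just proved. By Proposition~\ref{pr:above}, the $u$-equilibrium measure of $K$ is that of a unit ball, and this ball lies in $K$ by (P2).

If $q=n-2$ and $p>-2$, then $K$ contains a unit sphere by Proposition~\ref{pr:below}.

If $q=n-2$ and $p\le-2$, then $\diam(K)=2$ by \eqref{eq:diam}. Let $\widehat K$ be the convex hull of $K$ and $K'=(\widehat K-\widehat K)/2\subset\Bn$. The Brunn--Minkowski inequality says that $\Capa_{n-2}$ is concave under Minkowski combination of convex sets (\cite{B83,B84}; see \cite[Section 10]{CL24a}). For convex bodies, equality requires positive homothety \cite{CJL96,CC05}. Here
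\[
1\ge\Capa_{n-2}(K')\ge\Capa_{n-2}(\widehat K)\ge1 .
\]
A compact subset of a ball with the full $(n-2)$-capacity contains the boundary sphere, by uniqueness of the equilibrium measure. So $K'=\Bn$, and $\widehat K$ has interior. The equality case makes $-\widehat K$ a translate of $\widehat K$. Thus $\widehat K$ is a unit ball, whose boundary lies in $K$.

It remains to show that $K\setminus B$ is $p$-negligible. If $p\le-2$, then $\diam(K)\le2\rad_p(K)=2$ and $\partial B\subset K$, which force $K\subset B$. If $p>-2$, then the $p$-equilibrium measure of $B$ is supported in $K$ and has the maximal energy there, so $g_{K,p}=g_{B,p}$. This function is nonnegative on $\partial B$ and strictly increases along outward radial rays. Hence $K\setminus B$ is $p$-negligible by (P3). \qed

\subsection*{Proof of Corollary~\ref{co:volume}}
Let $q\nearrow n$ in Theorem~\ref{th:main} and use (P1). Since $\rad_q(K)$ is nonincreasing on $[n-2,n)$, equality forces $\rad_q(K)=\rad_p(K)$ for $q$ near $n$, and the equality statement of the theorem applies. The converse follows from (P4). \qed

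\subsection*{Proof of Theorem~\ref{th:highdim}}
(a) Take $n_0\ge q_0+2$ as in Proposition~\ref{pr:sphere}, and let $\sigma$ be the minimizing measure there, of radius $R$. Assume $\Capa_q(K)>0$ and rescale so that $\rad_q(K)=R$. The $q$-equilibrium measure $\mu$ of $K$ has $E_q(\mu)=E_q(\sigma)$ by (P2). The proposition therefore gives $E_p(\mu)\ge E_p(\sigma)$, and so $\rad_p(K)\ge R$.

If equality holds, then $\mu$ is a translate of $\sigma$, so that $K$ contains a sphere of radius $R$. The characterization of maximizers now follows as for Theorem~\ref{th:main}.

(b) Let $\mu$ be a $(-2)$-equilibrium measure, with mean $v$ and variance $r^2$. Then $\Capa_{-2}(K)^2=2r^2$, and so $\rad_{-2}(K)=r$. Moving a small amount of mass to $x\in K$ cannot increase the variance, which implies $|x-v|\le r$. Thus $K$ lies in a ball of radius $r$, and $\rad_q(K)\le r$.

(c) As $n\to\infty$, the ratio for the ball tends to $2^{-1/2-1/p}$ if $q>-2$, since $\Capa_q(\Bn)\to\sqrt2$ by the moment bounds in Step 1 of Section~\ref{sec:sphere}. It equals $2^{1/q-1/p}$ if $q\le-2$. Both numbers are less than $1$.

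In the spirit of \cite{BCH20}, let $K$ be the union of balls of small radius $\e$ centered at the vertices of a regular simplex with unit edges. Put $u=\max\{q,1\}$. Spreading mass $1/(n+1)$ uniformly over each boundary sphere gives $\Capa_u(K)^{-u}\le(1-2\e)^{-u}+O(1/n)$. By (P1),
\[
\frac{\Capa_q(K)}{\Capa_p(K)}\ge\frac{\Capa_u(K)}{\diam(K)}\ge\frac{1-2\e}{1+2\e}-o(1).
\]
For small fixed $\e$ and large $n$, this exceeds the ratio for the ball. \qed

\appendix

\section{\bf Facts about extended potentials}

As in Section~\ref{sec:gradient}, assume $n-2\le p<n$ and $p>-1$. The three lemmas below are standard in nature. Proofs are included so that $p\le0$ is covered. The averaging argument in the first is used for $p>0$ in \cite[Section 3]{CL26}.

\begin{lemma}[Continuity]\label{le:regular}
If $g_{K,p}=0$ almost everywhere on a ball $B\subset\Rn$, then it vanishes on all of $B$. If the compact set $K$ is a union of balls, then $g_{K,p}$ vanishes on $K$ and is continuous on $\Rnp$.
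\end{lemma}

\begin{proof}
Let $x\in B$ and $B_\e=x+\e(B-x)$. The average of $k_p(|w-y|)$ over $w\in B_\e$ tends to $k_p(|x-y|)$ as $\e\to0$. It is also at least $k_p(c|x-y|)$, for some $c=c(n,p)>0$. This is clear if $|x-y|\ge2\diam(B_\e)$, and otherwise follows by comparing with the average over the translate of $B_\e$ centered at $y$. The lower bound is $\mu$-integrable, since $g_{K,p}(x)\ge0$. Fatou's lemma now gives $g_{K,p}(x)\le0$.

By (P3) and (P4), this applies to each ball contained in $K$. Finally, a nonnegative upper semicontinuous function is continuous at its zeros.
\end{proof}

\begin{lemma}[Exterior maximum principle]\label{le:maxprinciple}
Let $F\subset\Rnp$ be compact, symmetric in $z$, and contain a ball of $\Rn$. Suppose $D$ is even in $z$, is $C^2$ outside $F$ and is continuous up to $\partial F$. If $L_pD\ge0$ outside $F$, $D\le0$ on $\partial F$, and $D=\ell+O(|X|^{-p-1})$ at infinity for some constant $\ell$, then $D\le0$ outside $F$.
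\end{lemma}

\begin{proof}
On $\{z=0\}$ the operator is $\Delta_x+(p+2-n)\partial_z^2$. So $L_pf\le0$ at every local maximum of an even function $f$. Since $L_pe^{x_1}>0$, the weak maximum principle holds on bounded symmetric open sets.

Let $\beta(X)$ be the average of $k_p(|X-y|)$ over $y$ in a ball of $\Rn$ contained in $F$. Then $\beta$ is continuous on $\Rnp$, satisfies $L_p\beta=0$ outside $F$, and equals $k_p(|X|)+O(|X|^{-p-1})$ at infinity.

Suppose $D(X_0)>0$. For small $\e>0$, the function $D-\e\beta$ is larger at $X_0$ than anywhere on $\partial F$. Its maximum $M(A)$ over $\{|X|=A\}$ is therefore nondecreasing for large $A$. But by \eqref{eq:product},
\[
M(2A)-M(A)=-\e\,k_p(2)A^{-p}+O(A^{-p-1})<0
\]
for large $A$, a contradiction.
\end{proof}

\begin{lemma}[Poisson formula]\label{le:poisson}
For $z\ne0$, let $P_X$ be the probability measure on $\Rn$ with density proportional to $|X-y|^{p-2n}$. Then
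\[
k_p(|X-w|)=\int k_p(|y-w|)\,dP_X(y),\qquad w\in\Rn .
\]
\end{lemma}

\begin{proof}
By translation and scaling, take $X=(0,1)$. Let $\xi,\eta\in\mathbb S^n$ correspond to $w,y$ under stereographic projection from the pole $N$. Then
\[
|\xi-\eta|=\frac{|y-w|}{|X-w|}\,|N-\eta|,
\]
and $dP_X(y)$ is proportional to $|N-\eta|^{-p}\,dS(\eta)$. Rotational symmetry gives
\[
\int_{\mathbb S^n}\big(k_p(|\xi-\eta|)-k_p(|N-\eta|)\big)\,dS(\eta)=0 .
\]
By \eqref{eq:product}, this says $\int k_p(|y-w|/|X-w|)\,dP_X(y)=0$. One more use of \eqref{eq:product} gives the formula.
\end{proof}

\end{document}
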